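\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathsf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}

\title{A Resolvent Flow and the Instability\\ of Many-Body Localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

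\begin{document}
\maketitle

\begin{abstract}
We consider spin systems on $\Z^d$ with arbitrarily strong stationary disorder, perturbed by independent random interactions of strength $\e_L$ on the cubes of side $L$. If $\log(1/\e_L)=o(L^d)$, we prove that the dynamics at infinite temperature is almost surely ergodic, so that there is no nontrivial conserved quantity. This covers arbitrarily small perturbations that decay exponentially, at any rate, in dimension $d\geq2$, or subexponentially in dimension one. These are the two regimes in which De Roeck and Huveneers predicted that many-body localization is unstable. For chains with $\e_L=\e e^{-\kappa L}$, we show that the long-time autocorrelation of a spin is at most $8\kappa$ at every disorder, and that no complete set of local integrals of motion exists if $\kappa<\frac14\log 2$. The proof combines (1) a resolvent flow for a subsystem coupled to an arbitrary environment, (2) a maximum principle for this flow that needs no local law, and (3) a contraction estimate for the information stored in a cube.
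\end{abstract}

\noindent{\it Keywords}: Many-body localization, Quantum ergodicity, Eigenvector moment flow.

\tableofcontents

\section{Introduction}

Strong disorder stops the motion of a single quantum particle \cite{And}. Basko, Aleiner and Altshuler \cite{BAA} argued that it can also prevent an interacting system from reaching equilibrium. This phenomenon, many-body localization, is usually described by a complete set of local integrals of motion: commuting conserved quantities, one for each site, that are dressed versions of the physical spins \cite{SPA,HNO}. For strongly disordered chains, Imbrie \cite{Imb} derived this picture from an assumption on level statistics. Unconditional results on the localized side include the absence of normal heat conduction \cite{DGHP} and localization in the quantum sun model \cite{DHa}. See \cite{Huv} for a recent survey.

A basic question is whether this phase is stable. De Roeck and Huveneers \cite{DH} compared the coupling across a region of diameter $L$ with the level spacing of that region, which is of order $2^{-L^d}$. They predicted that, however strong the disorder, localization is destroyed
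\begin{enumerate}
\item[(a)] in every dimension $d\geq2$;
\item[(b)] in dimension one, if the interactions decay more slowly than exponentially;
\item[(c)] in dimension one, if the couplings decay like $e^{-\kappa L}$ with $\kappa<\frac12\log2$.
\end{enumerate}
Their argument, the avalanche theory, assumes that the relevant eigenvectors behave like those of a random matrix; see also \cite{DI,GH}. The instability is expected only at very long times, and numerical work in two dimensions has been read both for and against it \cite{PBA,WPS}. We are not aware of a proof of any of the three predictions.

One difficulty is that there are few tools to show that an interacting system has no conserved quantity. Ergodicity is known for quasi-free dynamics \cite{Rob}, for some Clifford automata \cite{KR}, and along almost every space-time ray \cite{AD}, which says nothing about a fixed site. Algebraic methods exclude conserved quantities that are sums of strictly local terms \cite{Shi}, but not those with tails. We refer to \cite{JPT} for the general problem. In random matrix theory, it is well understood how a small perturbation of a {\it whole} finite system mixes its eigenvectors \cite{Deu,vSW1,Ben,CEH}, and this has been iterated over scales for hierarchical one-particle models \cite{vSW2}. These results do not apply to an infinite spin system. A weak perturbation supported in a cube needs a very long time to act, and during this time the cube is strongly coupled to its complement.

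In this paper we prove (a) and (b) for random quasi-local interactions, in the strong form of ergodicity. We also prove (c), with $\frac14$ in place of $\frac12$, in the form of the absence of a complete set of integrals of motion. We start from any stationary Hamiltonian and add an independent random term on each cube, as small as we like. Perturbations of this type, indexed by cubes and exponentially small in their side, form a standard class in the stability theory of quantum phases \cite{BHM}.

Our argument uses a matrix Brownian motion, as does the eigenvector moment flow of Bourgade and Yau \cite{BY}. They showed that, under Dyson Brownian motion, the moments of the eigenvector coordinates follow a random walk on the spectrum with rates $N^{-1}(\lambda_k-\lambda_j)^{-2}$. When these rates are smoothed on a scale $\eta$, their sum is $\im m(\lambda_k+\ii\eta)/\eta$, where $m$ is the Stieltjes transform. A maximum principle turns this total rate into a relaxation estimate.

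We let the random term on a single cube play the role of the Brownian motion. It acts on one tensor factor only, so the rates depend on the eigenvectors, and $m$ becomes a matrix acting on the rest of the system. No local law is available for this matrix. We therefore follow only the mass in a subspace of exponentially small relative dimension, and we move only the matrix entries that connect this subspace to its complement. Then $m$ is almost frozen and the mass that leaves almost never returns. The resolvent approximately follows a killed flow, for which a maximum principle holds. The killing rate is bounded below for a simple reason: few states lie where the density of states is small.

The conclusion is that small subspaces are far from conserved, whatever the environment does. We convert this into an entropy inequality: the time evolution contracts the information stored in a cube, down to a level set by the size of the perturbation. A conserved quantity, on the other hand, would store an amount of information proportional to the volume.

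\medskip
We now define the model. For finite $\Lambda\subset\Z^d$ let $\cA_\Lambda=\bigotimes_{x\in\Lambda}M_2(\C)$. Elements of these algebras are called local observables. The normalized trace $\tau$ is the equilibrium state at infinite temperature. Let $L^2(\tau)$ be the completion of the local observables for $\|A\|_2=\tau(A^*A)^{1/2}$, and let $\mathcal N\subset L^2(\tau)$ be the von Neumann algebra that they generate. The Pauli strings, that is, finite tensor products of Pauli matrices together with the identity, form an orthonormal basis of $L^2(\tau)$.

A cube of side $L$ is a translate $Q$ of $\{1,\dots,L\}^d$. An interaction is a family $\Phi=(\Phi_Q)$ of self-adjoint elements $\Phi_Q\in\cA_Q$, indexed by cubes, such that
\[
\|\Phi\|:=\sup_{L\geq1}\ \sup_{Q\text{ of side }L}L^{2d+2}\|\Phi_Q\|<\infty .
\]
Every bounded finite-range interaction can be written in this way. The Hamiltonians $H_\Lambda=\sum_{Q\subset\Lambda}\Phi_Q$ define a dynamics $\alpha_u(A)=\lim_{\Lambda\uparrow\Z^d}e^{\ii uH_\Lambda}Ae^{-\ii uH_\Lambda}$, which extends to a unitary group on $L^2(\tau)$; see Appendix A. By the mean ergodic theorem, the limit
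\[
\overline A=\lim_{T\to\infty}\frac1T\int_0^T\alpha_u(A)\,\rd u
\]
exists in $L^2(\tau)$. It is the orthogonal projection of $A$ on the conserved quantities, and for $A=A^*$ the number $\|\overline A\|_2^2$ is the long-time average of the autocorrelation $\tau(A\alpha_u(A))$. The dynamics is {\it ergodic} if $\overline A=\tau(A)$ for all $A$.

\begin{definition}\label{def:model}
We consider the random interaction given, on a cube $Q$ of side $L$, by
\begin{equation}\label{eq:model}
\Phi_Q=\Psi_Q+\e_L\,W_Q\,\ind_{\|W_Q\|\leq|Q|},\qquad W_Q=2^{-|Q|}\sum_S\xi_{Q,S}\,S,
\end{equation}
where $S$ runs over the $4^{|Q|}$ Pauli strings in $\cA_Q$. We assume the following for some constant $M\geq1$.
\begin{enumerate}
\item[(i)] The background $\Psi$ is a random interaction with a translation invariant law, and $\|\Psi\|\leq M$.
\item[(ii)] The $\xi_{Q,S}$ are real, i.i.d.\ and independent of $\Psi$, with $\E\xi=0$, $\E\xi^2=1$ and $\E e^{y\xi}\leq e^{My^2}$ for all real $y$.
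\item[(iii)] The amplitudes are deterministic, with $0\leq\e_L\leq\min(1,ML^{-3d-2})$.
\end{enumerate}
The decay rate per unit volume is
\[
\kappa=\liminf_{L\to\infty}L^{-d}\log(1/\e_L)\in[0,\infty].
\]
\end{definition}

The constant $M$ is arbitrary. For instance, $\Psi$ may be the Heisenberg model in a bounded i.i.d.\ field of any strength, or in a quasi-periodic field with a uniform random phase. The $\xi_{Q,S}$ may be random signs. If they are Gaussian, $W_Q$ is a GUE matrix. The indicator in \eqref{eq:model} only serves to keep the interaction bounded.

The next notion covers both the physical spins and their dressed versions.

\begin{definition}\label{def:spin}
A spin family with spacing $\ell\geq1$ is a family $(A_x)_{x\in\ell\Z^d}$ of elements of $\mathcal N$, depending measurably on $(\Psi,\xi)$, with the following properties.
\begin{enumerate}
\item[(i)] Almost surely, the $A_x$ are commuting self-adjoint unitaries, and $\tau(A_{x_1}\cdots A_{x_n})=0$ for all $n\geq1$ and distinct $x_1,\dots,x_n$.
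\item[(ii)] The family is covariant: $A_x$ is the translate by $x$ of $A_0$, evaluated in the disorder seen from $x$.
\end{enumerate}
A complete set of local integrals of motion is a spin family with spacing $1$ such that $\overline{A_x}=A_x$ almost surely.
\end{definition}

No rate of decay is imposed on the tails of $A_x$. For $|y|\leq1$ let
\begin{equation}\label{eq:phi}
\phi(y)=\frac{1+y}2\log(1+y)+\frac{1-y}2\log(1-y)=\sum_{n\geq1}\frac{y^{2n}}{2n(2n-1)} .
\end{equation}
This function increases on $[0,1]$ from $0$ to $\log2$, and $\phi(y)\geq y^2/2$.

\begin{theorem}\label{thm:main}
Let $\Phi$ be as in Definition \ref{def:model}, and let $(A_x)$ be a spin family with spacing $\ell$. Then $q=\E\|\overline{A_0}\|_2^2$ satisfies
\[
\phi(\sqrt q)\leq4\kappa\ell^d .
\]
In particular, $q\leq8\kappa\ell^d$.
\end{theorem}

The bound does not involve the background or the overall size of the perturbation. Its first consequence concerns predictions (a) and (b).

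\begin{corollary}[Ergodicity at every disorder]\label{cor:erg}
If $\kappa=0$, then almost surely the dynamics is ergodic, and the only conserved quantities in $L^2(\tau)$ are the constants. This holds for
\[
\e_L=\e\, e^{-aL^b},\qquad 0<\e\leq1,\quad a>0,\quad 0<b<d .
\]
In particular it holds for exponential decay at any rate if $d\geq2$, and for stretched exponential decay if $d=1$.
\end{corollary}

Thus for $d\geq2$ no localized system is stable under small exponentially decaying perturbations, however short their decay length. The next consequence concerns (c). We write $Z_x$ for the third Pauli matrix at $x$.

\begin{corollary}[Chains with exponential decay]\label{cor:chain}
Let $d=1$ and $\e_L=\e e^{-\kappa L}$, with $0<\e\leq1$ and $\kappa>0$. Then $\E\|\overline{Z_0}\|_2^2\leq8\kappa$. If $\kappa<\frac14\log2$, there is no complete set of local integrals of motion, and $\E\|\overline{Z_0}\|_2^2$ is at most a constant smaller than $1$ that depends only on $\kappa$.
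\end{corollary}

Localization is often phrased in terms of eigenvectors: in \cite{Imb}, the expectation of $Z_0$ in most eigenvectors is close to $\pm1$. Here we find the opposite behaviour.

\begin{corollary}[Quantum ergodicity]\label{cor:QE}
Let $\Lambda$ increase to $\Z^d$ along a sequence of cubes, and let $(\psi_k)$ be any orthonormal eigenbasis of $H_\Lambda$. For every local observable $A$,
\[
\limsup_{\Lambda}\ 2^{-|\Lambda|}\sum_k\big|\psi_k^*A\psi_k-\tau(A)\big|^2\leq\|\overline A-\tau(A)\|_2^2 .
\]
If $\kappa=0$, then almost surely the left-hand side vanishes for all local $A$.
\end{corollary}

These results have three limitations. First, the many-body terms $W_Q$ are present in the Hamiltonian. We do not treat finite-range models, where the avalanche theory expects large baths to be created by rare regions; our argument does not use rare regions. Second, the threshold in Corollary \ref{cor:chain} is half of the predicted one, and for $\kappa>0$ we bound the conserved part of a spin without showing that it vanishes. Third, we work at infinite temperature and with time averages.

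\medskip
Section 2 introduces the flow. Section 3 contains the maximum principle and the estimate on the escape from small subspaces, for a Gaussian perturbation in finite dimension. In Section 4 we transfer this estimate to the infinite system with general couplings, and deduce the contraction of information. The main results are proved in Section 5. Appendix A collects two standard facts.

\section{The eigenvector flow in an environment}

\subsection{Partial traces}

In Sections 2 and 3 the Hilbert space is $\C^N\otimes\mathcal K$, with $\mathcal K$ of finite dimension. No estimate will depend on this dimension, and $C$ denotes an absolute constant. We write $\tau$ for the normalized trace, $\|X\|_1=\tau(|X|)$, $\|X\|_2=\tau(X^*X)^{1/2}$, and $\|X\|$ for the operator norm. We also set $\im X=(X-X^*)/2\ii$. A matrix on $\C^N$ is identified with its tensor product with the identity.

Let $(e_a)$ be an orthonormal basis of $\C^N$. For $X=\sum_{a,b}e_ae_b^*\otimes X_{ab}$, the normalized partial trace is
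\[
\m(X)=\frac1N\sum_a1\otimes X_{aa}.
\]
The map $\m$ is positive, preserves $\tau$, and is a contraction for each of the three norms. Its values commute with all matrices on $\C^N$, and $\tau(YX)=\tau(Y\m(X))$ if $Y$ acts only on $\mathcal K$. If $P$ is an orthogonal projection on $\C^N$ with $\tau(P)\leq p$, then
\begin{equation}\label{eq:small}
\m(PX)=\m(PXP),\qquad\|\m(PX)\|\leq p\|X\|,\qquad\|P\,\m(X)\|_1\leq p\|X\|_1 .
\end{equation}

\subsection{The jump rates}

This subsection is a guide to what follows and is not used in the proofs. Add to a Hermitian matrix a Hermitian Brownian motion $B_s$ on $\C^N$, with entries of variance $s/N$. The coefficient of $\psi_j$ in $\rd\psi_k$ is $\psi_j^*(\rd B)\psi_k/(\lambda_k-\lambda_j)$. Its quadratic variation is $c_{kj}\,\rd s$, where
\[
c_{kj}=\frac{\psi_k^*\,\m(\psi_j\psi_j^*)\,\psi_k}{(\lambda_k-\lambda_j)^2}.
\]
If $\mathcal K=\C$, these are the rates of the eigenvector moment flow. Let $G(z)=\sum_j\psi_j\psi_j^*/(\lambda_j-z)$ be the resolvent. Smoothing the rates as in \cite[Section 4]{BY} gives
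\[
\sum_j\frac{\psi_k^*\,\m(\psi_j\psi_j^*)\,\psi_k}{(\lambda_k-\lambda_j)^2+\eta^2}=\frac1\eta\,\psi_k^*\,\m\big(\im G(\lambda_k+\ii\eta)\big)\,\psi_k .
\]
So the matrix $\m(\im G)$ plays the role of the density of states, and it governs the rate at which mass leaves an eigenvector. Since $c_{kj}$ depends on the eigenvectors, their moments do not satisfy a closed equation one by one. Their generating function $G$ does, and we work with it.

\subsection{The killed flow}\label{sec:killed}

Fix a projection $P$ on $\C^N$ with $\tau(P)\leq p$, and let $P^\perp=1-P$. Choose the basis so that $e_1,\dots,e_r$ span the range of $P$. Let $\beta_{ba}$ be independent complex Brownian motions with $\E|\beta_{ba}(s)|^2=s$. Given a deterministic Hermitian matrix $H_0$, set
\[
V_s=\frac1{\sqrt N}\sum_{a\leq r<b}\beta_{ba}(s)\,e_be_a^*,\qquad B_s=V_s+V_s^*,\qquad H_s=H_0+B_s .
\]
Then $V_s=V_sP$ and $\E\|V_s\|_2^2\leq ps$. For any matrix $X$,
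\begin{equation}\label{eq:cov}
\rd B\,X\,\rd B=\Sigma(X)\,\rd s,\qquad\Sigma(X)=P\,\m(P^\perp X)+P^\perp\m(PX).
\end{equation}
The first term of $\Sigma$ describes jumps out of the range of $P$. The second describes jumps into it, and is small by \eqref{eq:small}.

For $z=E+\ii\eta$ with $\eta>0$, let $G_s=(H_s-z)^{-1}$, $g=\m(G_0)$ and $\rho_0=\im g\geq0$. We follow the resolvent along a characteristic, as in \cite{vSW1,Bou}, but we shift the spectral parameter only on the range of $P$, and by a matrix. For a fixed $t>0$ and $0\leq s\leq t$, let
\begin{equation}\label{eq:R}
R_s=\big(H_s-z-(t-s)Pg\big)^{-1}.
\end{equation}
Thus $R_t=G_t$, while $R_0$ is the resolvent of $H_0$ with killing at rate $t\rho_0$ on the range of $P$.

\begin{lemma}\label{lem:ward}
The matrix $R_s$ is well defined, $\|R_s\|\leq\eta^{-1}$, and
\begin{equation}\label{eq:ward}
\im R_s=R_s^*\big(\eta+(t-s)P\rho_0\big)R_s=R_s\big(\eta+(t-s)P\rho_0\big)R_s^* .
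\end{equation}
For any matrix $X$ that does not depend on $E$,
\begin{equation}\label{eq:int}
\int\tau\big(X^*(\im R_s)X\big)\rd E=\pi\|X\|_2^2,\qquad
\max\Big(\int\|R_sX\|_2^2\,\rd E,\int\|XR_s\|_2^2\,\rd E\Big)\leq\frac\pi\eta\|X\|_2^2 .
\end{equation}
The bound on the norm and \eqref{eq:int} also hold for $G_s$.
\end{lemma}

\begin{proof}
The matrix inverted in \eqref{eq:R} has imaginary part $-\eta-(t-s)P\rho_0\leq-\eta$. This gives invertibility, the bound on the norm, and \eqref{eq:ward}. The function $F(z)=\tau(X^*R_sX)$ is analytic in the upper half plane, has nonnegative imaginary part, and satisfies $-\ii yF(\ii y)\to\|X\|_2^2$ as $y\to\infty$. Hence it is the Stieltjes transform of a positive measure of mass $\|X\|_2^2$, which is the first part of \eqref{eq:int}. The second part follows because $\eta R_s^*R_s$ and $\eta R_sR_s^*$ are at most $\im R_s$. The proof for $G_s$ is the same.
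\end{proof}

\begin{lemma}\label{lem:ito}
We have
\begin{equation}\label{eq:ito}
\rd R_s=-R_s(\rd B_s)R_s+R_s\Big(P\,\m(R_s-G_0)+(P^\perp-P)\,\m(PR_s)\Big)R_s\,\rd s .
\end{equation}
\end{lemma}

\begin{proof}
The differential of $R_s^{-1}$ is $\rd B_s+Pg\,\rd s$. By It\^o's formula and \eqref{eq:cov}, the drift of $R_s$ is $R_s(\Sigma(R_s)-Pg)R_s$. Now insert $\m(P^\perp R_s)=\m(R_s)-\m(PR_s)$.
\end{proof}

\section{Maximum principle}

For a Hermitian matrix $H$ and a projection $P$, we measure the mass that stays in the range of $P$ up to times of order $1/\eta$ by
\[
r_\eta(P;H)=2\eta\int_0^\infty e^{-2\eta u}\,\tau\big(Pe^{\ii uH}Pe^{-\ii uH}\big)\rd u .
\]
Note that $0\leq r_\eta(P;H)\leq\tau(P)$. Since $G=(H-E-\ii\eta)^{-1}=\ii\int_0^\infty e^{-\ii u(H-E-\ii\eta)}\rd u$, Plancherel's theorem gives
\begin{equation}\label{eq:planch}
r_\eta(P;H)=\frac\eta\pi\int\|PGP\|_2^2\,\rd E .
\end{equation}
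We write $\Av$ for the uniform average over a finite set of labels $\sigma$. A family $(P_\sigma)$ of projections on $\C^N$ is called {\it $p$-small} if
\[
\tau(P_\sigma)\leq p\ \text{ for all }\sigma,\qquad\text{and}\qquad\Av P_\sigma\leq p\ \text{ as matrices}.
\]

\begin{theorem}\label{thm:escape}
Let $K$ be a Hermitian matrix on $\C^N\otimes\mathcal K$ with $\|K-\m(K)\|_2\leq J$, where $J\geq1$. Let $W$ be an $N\times N$ GUE matrix with entries of variance $1/N$, and let $H=K+\sqrt t\,W$. If $0<J\eta\leq t\leq1$, then every deterministic $p$-small family satisfies
\[
\Av\E\,r_\eta(P_\sigma;H)\leq Cp\left(\Big(\frac{J\eta}t\Big)^{2/5}+\frac{p\,t^2}{\eta^4}\right).
\]
\end{theorem}

\subsection{Comparison with the killed flow}

We keep the notation of Section \ref{sec:killed}. Taking $s=0$ in \eqref{eq:ward} and integrating with \eqref{eq:int}, we obtain
\begin{equation}\label{eq:max}
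t\int\tau\big(PR_0^*\,P\rho_0\,R_0P\big)\rd E\leq\int\tau(P\im R_0)\,\rd E\leq\pi p .
\end{equation}
This is the maximum principle for the killed flow: the killing rate, integrated over the time spent in the range of $P$, cannot exceed the initial mass. The next proposition allows us to apply it to the true flow.

\begin{proposition}\label{prop:flow}
If $0<\eta\leq t\leq1$, then
\begin{align}
\int\E\|G_t-G_0\|_1\,\rd E&\leq2\pi p\,\frac{\sqrt t}\eta,\label{eq:frozen}\\
\int\E\|P(G_t-R_0)P\|_2^2\,\rd E&\leq18\pi p^2\,\frac{t^2}{\eta^5}.\label{eq:close}
\end{align}
\end{proposition}

\begin{proof}
We use $\eta^2\leq t$ several times.

\smallskip\noindent{\it First step: the rates are almost frozen.}
The resolvent identity reads
\[
R_s-G_0=-R_s\big(V_sP+PV_s^*-(t-s)PgP\big)G_0 .
\]
Since $\|g\|\leq\eta^{-1}$, H\"older's inequality gives
\[
\|R_s-G_0\|_1\leq\|R_sV_s\|_2\|PG_0\|_2+\|R_sP\|_2\|V_s^*G_0\|_2+\frac{t-s}\eta\|R_sP\|_2\|PG_0\|_2 .
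\]
Integrate in $E$ using the Cauchy--Schwarz inequality and \eqref{eq:int}. As $\E\|V_s\|_2\leq\sqrt{pt}$, we get
\begin{equation}\label{eq:L1}
\int\E\|R_s-G_0\|_1\,\rd E\leq\pi p\Big(\frac{2\sqrt t}\eta+\frac{t-s}{\eta^2}\Big)\leq\frac{3\pi pt}{\eta^2}.
\end{equation}
For $s=t$, the first inequality is \eqref{eq:frozen}.

\smallskip\noindent{\it Second step: the drift.}
Let $\Delta=P(R_t-R_0)P$. Write $\Delta=\mathcal M+\mathcal D$, where $\mathcal M$ and $\mathcal D$ come from the martingale part and from the drift in \eqref{eq:ito}. By \eqref{eq:small},
\[
\|\mathcal D\|_1\leq\int_0^t\Big(\frac p{\eta^2}\|R_s-G_0\|_1+\frac p\eta\|PR_s\|_2\|R_sP\|_2\Big)\rd s .
\]
With \eqref{eq:L1} and \eqref{eq:int}, this yields
\begin{equation}\label{eq:drift}
\int\E\|\mathcal D\|_1\,\rd E\leq\frac{3\pi p^2t^2}{\eta^4}+\frac{\pi p^2t}{\eta^2}\leq\frac{4\pi p^2t^2}{\eta^4}.
\end{equation}

\smallskip\noindent{\it Third step: the martingale.}
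By the It\^o isometry and \eqref{eq:cov},
\[
\E\|\mathcal M\|_2^2=\int_0^t\E\,\tau\big(PR_s^*\,\Sigma(R_s^*PR_s)\,R_sP\big)\rd s .
\]
The first term of $\Sigma(R_s^*PR_s)$ is $PY$, where $Y=\m(P^\perp R_s^*PR_s)\geq0$ and $\tau(Y)\leq\|PR_s\|_2^2$. Its contribution to the trace is at most $\eta^{-2}\tau(PY)\leq p\eta^{-2}\|PR_s\|_2^2$. The second term has norm at most $p\eta^{-2}$ by \eqref{eq:small}, so it contributes at most $p\eta^{-2}\|R_sP\|_2^2$. Hence
\begin{equation}\label{eq:mart}
\int\E\|\mathcal M\|_2^2\,\rd E\leq\frac{2\pi p^2t}{\eta^3}\leq\frac{2\pi p^2t^2}{\eta^5}.
\end{equation}

\smallskip\noindent{\it Fourth step: conclusion.}
We have $\|\Delta\|_2^2\leq\|\Delta\|_2\|\mathcal M\|_2+\|\Delta\|\,\|\mathcal D\|_1$ and $\|\Delta\|\leq2/\eta$. Therefore
\[
\|\Delta\|_2^2\leq\|\mathcal M\|_2^2+\frac4\eta\|\mathcal D\|_1 ,
\]
and \eqref{eq:close} follows from \eqref{eq:drift} and \eqref{eq:mart}.
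\end{proof}

\subsection{Where the density of states is small}

The following deterministic lemma replaces the local law. It says that the region where the killing rate is small carries little spectral weight.

\begin{lemma}\label{lem:dos}
Let $H$ be Hermitian, $G=(H-E-\ii\eta)^{-1}$ and $\rho=\m(\im G)$. For $\gamma>0$ let $\chi=\ind(\rho\leq\gamma)$ be the corresponding spectral projection of $\rho$. Then, for all $w>0$,
\[
\frac1\pi\int\tau(\chi\rho)\,\rd E\leq w\gamma+\frac{4\|H-\m(H)\|_2^2}{w^2}+\frac{2\eta}w .
\]
\end{lemma}

\begin{proof}
Let $\zeta=\ind(|\m(H)-E|\leq w)$, a projection that acts only on $\mathcal K$. Since $\chi\rho\leq\gamma$ and $\chi\rho\leq\rho$,
\[
\tau(\chi\rho)\leq\gamma\,\tau(\zeta)+\tau(\zeta^\perp\rho)=\gamma\,\tau(\zeta)+\tau(\zeta^\perp\im G).
\]
We have $\int\tau(\zeta)\rd E=2w$. For the other term, let $(X,Y)$ be a pair of real random variables that takes the value $(x,y)$ with probability $\tau\big(\ind(\m(H)=x)\ind(H=y)\big)$. The second moment of $X-Y$ is $\|H-\m(H)\|_2^2$. If $\mathsf c$ is an independent standard Cauchy variable, then
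\[
\frac1\pi\int\tau(\zeta^\perp\im G)\,\rd E=\Prob\big(|X-Y-\eta\mathsf c|>w\big)\leq\Prob\big(|X-Y|>w/2\big)+\Prob\big(\eta|\mathsf c|>w/2\big).
\]
Chebyshev's inequality and the bound $\Prob(|\mathsf c|>y)\leq1/y$ finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:escape}}

Let $G$, $\rho$ and $\chi$ be as in Lemma \ref{lem:dos}, for $H=K+\sqrt t\,W$. They do not depend on $\sigma$, and $\chi$ commutes with each $P_\sigma$. We split the integrand of \eqref{eq:planch} as
\[
\|P_\sigma GP_\sigma\|_2^2=\|\chi P_\sigma GP_\sigma\|_2^2+\|\chi^\perp P_\sigma GP_\sigma\|_2^2 .
\]

For the first term, use $\eta GG^*=\im G$ and $\Av P_\sigma\leq p$:
\[
\eta\Av\|\chi P_\sigma GP_\sigma\|_2^2\leq\eta\Av\|P_\sigma\chi G\|_2^2=\Av\tau\big(P_\sigma\,\chi(\im G)\chi\big)\leq p\,\tau(\chi\rho).
\]
Since $\E\|H-\m(H)\|_2^2\leq J^2+t\leq2J^2$, Lemma \ref{lem:dos} gives
\begin{equation}\label{eq:low}
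\frac\eta\pi\int\Av\E\|\chi P_\sigma GP_\sigma\|_2^2\,\rd E\leq p\Big(w\gamma+\frac{8J^2}{w^2}+\frac{2\eta}w\Big).
\end{equation}

For the second term, fix $P=P_\sigma$ and write $H=H_0+\sqrt t\,(P^\perp WP+PWP^\perp)$. By the unitary invariance of the GUE, the last summand is independent of $H_0$ and has the law of $B_t$. We may therefore condition on $H_0$ and realize $H$ as $H_t$, so that $G=G_t$. We have
\[
\|\chi^\perp PG_tP\|_2^2\leq2\|\chi^\perp PR_0P\|_2^2+2\|P(G_t-R_0)P\|_2^2 .
\]
Moreover $\gamma\chi^\perp\leq\rho$, and $\|P(\rho-\rho_0)\|_1\leq p\|G_t-G_0\|_1$ by \eqref{eq:small}. Thus
\[
\gamma\|\chi^\perp PR_0P\|_2^2\leq\tau\big(PR_0^*\,P\rho\,R_0P\big)\leq\tau\big(PR_0^*\,P\rho_0\,R_0P\big)+\frac p{\eta^2}\|G_t-G_0\|_1 .
\]
By \eqref{eq:max} and Proposition \ref{prop:flow},
\begin{equation}\label{eq:high}
\frac\eta\pi\int\E\|\chi^\perp PGP\|_2^2\,\rd E\leq\frac{2p\eta}{\gamma t}+\frac{4p^2\sqrt t}{\gamma\eta^2}+\frac{36p^2t^2}{\eta^4}.
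\end{equation}

Finally, set $\theta=(J\eta/t)^{1/5}\leq1$, $w=J/\theta$ and $\gamma=\theta^3/J$. Then $w\gamma$, $J^2/w^2$ and $\eta/(\gamma t)$ are all equal to $\theta^2$, and $\eta/w\leq\theta^2$. Also $1/\gamma\leq t/\eta$, so that $\sqrt t/(\gamma\eta^2)\leq t^2/\eta^4$. Adding \eqref{eq:low} and \eqref{eq:high} proves the theorem. \qed

\section{Contraction of information}

We return to the model \eqref{eq:model}. In this section $Q$ is a fixed cube of side $L\geq2$ with $\e_L>0$, and $N=2^{|Q|}$. We freeze $\Psi$ and all couplings except those in $W_Q$, and write $\E_Q$ for the expectation over $W_Q$. Constants $C$ now depend only on $M$. In particular, they do not depend on the frozen variables.

Let $\mathsf E_Q$ be the orthogonal projection of $L^2(\tau)$ on $\cA_Q$, that is, the normalized partial trace over the complement of $Q$. Define
\begin{equation}\label{eq:T}
\cT:\cA_Q\to\cA_Q,\qquad\cT X=\E_Q\,\mathsf E_Q\overline X .
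\end{equation}
This map is linear, positive, unital and trace preserving, because each of its three factors is. Moreover $\tau(Y^*\cT X)=\E_Q\,\tau(\overline Y^{\,*}\overline X)$, so $\cT$ is positive semidefinite for the scalar product of $L^2(\tau)$.

\subsection{A comparison argument}

We first remove the assumptions of Gaussian couplings and of finite volume. The replacement of the couplings is Lindeberg's method, which was used for sums of Pauli strings in \cite{CDBBT}.

\begin{proposition}\label{prop:sse}
For every $p>0$ and every $p$-small family of projections in $\cA_Q$,
\[
\Av\tau(P_\sigma\cT P_\sigma)\leq Cp\,\Big(\frac{p\,|Q|^4}{\e_L^4}\Big)^{1/11}.
\]
\end{proposition}

\begin{proof}
Set $t=\e_L^2$, $J=8M|Q|$ and $y=pJ^4t^{-2}$. The left-hand side is at most $p$, and it vanishes if $p<1/N$. We may therefore assume that $y<1$ and $p\geq1/N$. Let $\eta=ty^{5/22}/J$. Then $J\eta\leq t$ and
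\begin{equation}\label{eq:choice}
(J\eta/t)^{2/5}=pt^2\eta^{-4}=y^{1/11}.
\end{equation}

For finite $\Lambda\supset Q$, write $H_\Lambda=K+\sqrt t\,W_Q\ind_{\|W_Q\|\leq|Q|}$, with $K$ frozen. We take $\C^N$ to be the space of the spins in $Q$, and $\mathcal K$ that of the spins in $\Lambda\setminus Q$. The terms of $K$ that do not meet $Q$ are fixed by $\m$. A site belongs to $j^d$ cubes of side $j$, and the term of $K$ on such a cube has norm at most $2Mj^{-2d-2}$. Hence
\[
\|K-\m(K)\|\leq2|Q|\sum_{j\geq1}j^d\cdot2Mj^{-2d-2}\leq J .
\]

Let $P$ be one of the $P_\sigma$. By \eqref{eq:norm}, removing the indicator changes $\E_Q\,r_\eta(P;H_\Lambda)$ by at most $Cp/N$.

Next, replace the $N^2$ variables $\xi_{Q,S}$ by standard Gaussian variables, one at a time. Each of them multiplies a matrix of norm $\sqrt t/N$. By Duhamel's formula, the third derivative of $e^{\ii uH}Pe^{-\ii uH}$ in such a variable has norm at most $(2u\sqrt t/N)^3$. The third derivative of $r_\eta(P;H)$ is therefore at most $6p\,t^{3/2}(N\eta)^{-3}$ in absolute value. The first two moments match and the third absolute moments are bounded, so by Taylor's formula the total change of the expectation is at most $Cp\,t^{3/2}N^{-1}\eta^{-3}$.

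Since $1/N\leq p$ and $\eta\leq t\leq1$, both changes are at most $Cp^2t^2\eta^{-4}$. After the replacement $W_Q$ is a GUE matrix, because the $S/\sqrt N$ form an orthonormal basis of the Hermitian matrices for the scalar product $\Tr(XY)$. Theorem \ref{thm:escape} and \eqref{eq:choice} now give
\begin{equation}\label{eq:finite}
\Av\E_Q\,r_\eta(P_\sigma;H_\Lambda)\leq Cp\,y^{1/11},
\end{equation}
uniformly in $\Lambda$.

Let $\mu_P$ be the spectral measure of $P$ for the unitary group $\alpha_u$. The function $\tau(P\alpha_u(P))$ is real, so it equals $\int\cos(u\nu)\mu_P(\rd\nu)$. As $\Lambda\uparrow\Z^d$,
\[
r_\eta(P;H_\Lambda)\to\int\frac{4\eta^2}{4\eta^2+\nu^2}\,\mu_P(\rd\nu)\geq\mu_P(\{0\})=\|\overline P\|_2^2 .
\]
Since $\tau(P\cT P)=\E_Q\|\overline P\|_2^2$, the result follows from \eqref{eq:finite} by dominated convergence.
\end{proof}

\subsection{Entropy}

An {\it ensemble} is a finite family $\omega=(\omega_\sigma)$ of positive semidefinite elements of $\cA_Q$ with $\tau(\omega_\sigma)=1$ and $\Av\omega_\sigma=1$. The information that it carries about the label $\sigma$ is the Holevo quantity
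\[
\cI(\omega)=\Av\tau(\omega_\sigma\log\omega_\sigma)\in[0,\log N].
\]
The family $\cT\omega=(\cT\omega_\sigma)$ is again an ensemble. For classical Markov kernels, the link between the spreading of small sets and the contraction of entropy goes back to Ahlswede and G\'acs \cite{AG}. We need the following version.

\begin{proposition}\label{prop:sdpi}
For every ensemble $\omega$,
\begin{equation}\label{eq:sdpi}
\cI(\cT\omega)\leq\frac56\,\cI(\omega)+\frac23\log\frac1{\e_L}+C\log|Q| .
\end{equation}
Consequently, for every $k\geq1$,
\begin{equation}\label{eq:iter}
\cI(\cT^k\omega)\leq\Big(\frac56\Big)^k|Q|\log2+4\log\frac1{\e_L}+C\log|Q| .
\end{equation}
\end{proposition}

\begin{proof}
Let $I_0=[0,1]$, and $I_i=(e^{i-1},e^i]$ for $i\geq1$. Let $P_{\sigma,i}$ and $P'_{\sigma,i}$ be the spectral projections on $I_i$ of $\omega_\sigma$ and of $\cT\omega_\sigma$. All eigenvalues are at most $N$, so only the indices $0\leq i\leq|Q|$ occur. For $i\geq1$ we have $P_{\sigma,i}\leq e^{1-i}\omega_\sigma$. Hence the family $(P_{\sigma,i})_\sigma$ is $e^{1-i}$-small, and this is trivially true for $i=0$ as well. The same holds for $(P'_{\sigma,i})_\sigma$.

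Consider the probability measure
\[
\mu(i,j)=\Av\tau\big(P'_{\sigma,j}\,\cT(\omega_\sigma P_{\sigma,i})\big),\qquad0\leq i,j\leq|Q| .
\]
Its marginals are $\Av\tau(\omega_\sigma P_{\sigma,i})$ and $\Av\tau((\cT\omega_\sigma)P'_{\sigma,j})$. For $x\in I_i$ we have $x\log x\leq ix\leq x\log x+x+1$. Therefore
\begin{equation}\label{eq:means}
\sum_{i,j}i\,\mu(i,j)\leq\cI(\omega)+2,\qquad\sum_{i,j}j\,\mu(i,j)\geq\cI(\cT\omega).
\end{equation}

Let $b=4\log(|Q|/\e_L)$. We use in turn the bound $\omega_\sigma P_{\sigma,i}\leq e^iP_{\sigma,i}$, the Cauchy--Schwarz inequality for the positive semidefinite form defined by $\cT$, and Proposition \ref{prop:sse}:
\begin{align*}
\mu(i,j)&\leq e^i\Av\tau\big(P'_{\sigma,j}\cT P_{\sigma,i}\big)
\leq e^i\Big(\Av\tau\big(P'_{\sigma,j}\cT P'_{\sigma,j}\big)\Big)^{1/2}\Big(\Av\tau\big(P_{\sigma,i}\cT P_{\sigma,i}\big)\Big)^{1/2}\\
&\leq C\exp\Big(i-\frac6{11}(i+j)+\frac b{11}\Big)=C\exp\Big(\frac{5i-6j+b}{11}\Big).
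\end{align*}
It follows that $\sum_{i,j}\mu(i,j)\,e^{(6j-5i-b)/11}\leq C(|Q|+1)^2$. By Jensen's inequality,
\[
\sum_{i,j}(6j-5i)\,\mu(i,j)\leq b+C\log|Q| .
\]
Together with \eqref{eq:means}, this proves \eqref{eq:sdpi}. Iterating, and using $\cI(\omega)\leq|Q|\log2$, gives \eqref{eq:iter}.
\end{proof}

For the lower bound we use the superadditivity of information about independent bits. The argument is standard, and underlies Nayak's bound on random access codes \cite{Nay}.

\begin{lemma}\label{lem:super}
Let $\omega$ be an ensemble indexed by $\sigma\in\{-1,1\}^n$, and let $Y_x=\Av(\sigma_x\omega_\sigma)$ for $1\leq x\leq n$. Then $-1\leq Y_x\leq1$ and
\[
\cI(\omega)\geq\sum_{x=1}^n\tau\big(\phi(Y_x)\big).
\]
\end{lemma}

\begin{proof}
The average of $\omega_\sigma$ over all coordinates except $\sigma_x$ is $1+\sigma_xY_x$. It is nonnegative, which gives the bounds on $Y_x$. Let $\omega^{(x)}$ be the average of $\omega_\sigma$ over $\sigma_{x+1},\dots,\sigma_n$, so that $\omega^{(0)}=1$ and $\omega^{(n)}=\omega$. With the relative entropy $D(X\|X')=\tau(X\log X-X\log X')$, telescoping gives
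\[
\cI(\omega)=\sum_{x=1}^n\Av D\big(\omega^{(x)}\,\|\,\omega^{(x-1)}\big).
\]
The relative entropy is jointly convex in its two arguments \cite{Lin}. Averaging both arguments over $\sigma_1,\dots,\sigma_{x-1}$, we see that the $x$-th term is at least
\[
\frac12D(1+Y_x\|1)+\frac12D(1-Y_x\|1)=\tau\big(\phi(Y_x)\big).\qedhere
\]
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem \ref{thm:main}}

We may assume that $\kappa<\infty$. Let $\mathfrak H$ be the Hilbert space of random elements $Y$ of $L^2(\tau)$ for which $\|Y\|_{\mathfrak H}^2=\E\|Y\|_2^2$ is finite. Fix $k\geq1$, and a cube $Q$ of side $L\geq2$ with $\e_L>0$. The maps
\[
\Pi Y=\overline Y,\qquad\mathsf FY=\E_Q\,\mathsf E_QY
\]
are orthogonal projections in $\mathfrak H$. The range of $\mathsf F$ consists of the random elements of $\cA_Q$ that do not depend on $W_Q$. On this range $\cT=\mathsf F\Pi$, by \eqref{eq:T}.

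\smallskip\noindent{\it First step: an upper bound on the memory.}
Let $X=Q\cap\ell\Z^d$. For $\sigma\in\{-1,1\}^X$, define
\[
\omega_\sigma=\mathsf F\prod_{x\in X}(1+\sigma_xA_x).
\]
By Definition \ref{def:spin} (i), this is an ensemble for almost every value of the frozen variables, and $\Av(\sigma_x\omega_\sigma)=\mathsf FA_x$. Apply Lemma \ref{lem:super} and \eqref{eq:iter} to $\cT^k\omega$. With $Y_x=(\mathsf F\Pi)^k\mathsf FA_x$, we obtain
\[
\sum_{x\in X}\tau\big(\phi(Y_x)\big)\leq\Big(\frac56\Big)^k|Q|\log2+4\log\frac1{\e_L}+C\log|Q| .
\]
By \eqref{eq:phi}, $\phi(y)$ is a convex function of $y^2$. Jensen's inequality gives $\E\,\tau(\phi(Y_x))\geq\phi(\|Y_x\|_{\mathfrak H})$, and so
\begin{equation}\label{eq:upper}
\sum_{x\in X}\phi\big(\|Y_x\|_{\mathfrak H}\big)\leq\Big(\frac56\Big)^k|Q|\log2+4\log\frac1{\e_L}+C\log|Q| .
\end{equation}

\smallskip\noindent{\it Second step: the conserved part survives.}
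For $r\geq1$, let $\mathfrak H_r\subset\mathfrak H$ consist of the random observables that are supported in $[-r,r]^d$ and depend only on $\Psi$ and on the couplings of the cubes of side at most $r$. These subspaces increase with $r$, and their union is dense by the martingale convergence theorem. Hence
\[
\delta_r:=\max\Big(\operatorname{dist}(A_0,\mathfrak H_r),\ \operatorname{dist}(\overline{A_0},\mathfrak H_r)\Big)\to0\qquad\text{as }r\to\infty .
\]
The sequence $\delta_r$ does not depend on $Q$.

Suppose that $x\in X$ satisfies $x+[-r,r]^d\subset Q$. Then $L>r$, and the translate of $\mathfrak H_r$ by $x$ lies in the range of $\mathsf F$. The family $(\overline{A_x})$ is covariant, since $(A_x)$ and the dynamics are. By stationarity,
\[
\|\mathsf FA_x-A_x\|_{\mathfrak H}\leq\delta_r,\qquad\|\mathsf F\overline{A_x}-\overline{A_x}\|_{\mathfrak H}\leq\delta_r,\qquad\|\overline{A_x}\|_{\mathfrak H}=\sqrt q .
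\]
For any $Y\in\mathfrak H$, we therefore have
\[
\|\mathsf F\Pi Y-\overline{A_x}\|_{\mathfrak H}\leq\|\Pi Y-\overline{A_x}\|_{\mathfrak H}+\delta_r\leq\min\big(\|Y-A_x\|_{\mathfrak H},\|Y-\overline{A_x}\|_{\mathfrak H}\big)+\delta_r .
\]
Starting from $Y=\mathsf FA_x$ and using this bound $k$ times, we get $\|Y_x-\overline{A_x}\|_{\mathfrak H}\leq(k+1)\delta_r$. Thus
\begin{equation}\label{eq:lower}
\|Y_x\|_{\mathfrak H}\geq\sqrt q-(k+1)\delta_r .
\end{equation}

\smallskip\noindent{\it Third step: conclusion.}
Keep $k$ and $r$ fixed, and let $L\to\infty$ along a sequence on which $L^{-d}\log(1/\e_L)\to\kappa$. The bound \eqref{eq:lower} applies to $(\ell^{-d}+o(1))|Q|$ sites of $X$, and the other terms in \eqref{eq:upper} are nonnegative. Dividing \eqref{eq:upper} by $|Q|$, we obtain
\[
\ell^{-d}\,\phi\Big(\big(\sqrt q-(k+1)\delta_r\big)_+\Big)\leq\Big(\frac56\Big)^k\log2+4\kappa .
\]
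Let first $r\to\infty$ and then $k\to\infty$. This gives $\phi(\sqrt q)\leq4\kappa\ell^d$. The last assertion follows from $\phi(y)\geq y^2/2$. \qed

\subsection{Proof of Corollaries \ref{cor:erg} and \ref{cor:chain}}

Let $S\neq1$ be a Pauli string supported in a cube of side $\ell$. Its translates by $\ell\Z^d$ have disjoint supports, so they form a spin family with spacing $\ell$. If $\kappa=0$, Theorem \ref{thm:main} shows that $\overline S=0$ almost surely. There are countably many Pauli strings, and they form a basis of $L^2(\tau)$. Hence, almost surely, $\overline A=\tau(A)$ for all $A\in L^2(\tau)$. The amplitudes $\e e^{-aL^b}$ satisfy Definition \ref{def:model} (iii) if $M$ is large enough, and they have $\kappa=0$ for $b<d$. This proves Corollary \ref{cor:erg}.

For Corollary \ref{cor:chain}, the family $(Z_x)$ has spacing $1$. So $q=\E\|\overline{Z_0}\|_2^2$ satisfies $q\leq8\kappa$, and $q\leq(\phi^{-1}(4\kappa))^2<1$ if $4\kappa<\log2$. A complete set of local integrals of motion would have spacing $1$ and $q=1$, which forces $\log2=\phi(1)\leq4\kappa$. \qed

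\subsection{Proof of Corollary \ref{cor:QE}}

We may assume that $\tau(A)=0$. For $T>0$ let $A_{T,\Lambda}=T^{-1}\int_0^Te^{\ii uH_\Lambda}Ae^{-\ii uH_\Lambda}\rd u$. The matrices $A$ and $A_{T,\Lambda}$ have the same diagonal entries in the basis $(\psi_k)$. Therefore
\[
2^{-|\Lambda|}\sum_k|\psi_k^*A\psi_k|^2\leq\|A_{T,\Lambda}\|_2^2 .
\]
As $\Lambda\uparrow\Z^d$, the right-hand side converges to $\|T^{-1}\int_0^T\alpha_u(A)\rd u\|_2^2$. This in turn tends to $\|\overline A\|_2^2$ as $T\to\infty$. The last assertion follows from Corollary \ref{cor:erg}. \qed

\appendix
\section{The thermodynamic limit and the norm of $W_Q$}

We use the following result of Nachtergaele, Ogata and Sims \cite{NOS}. Suppose that
\[
\sup_{x,y\in\Z^d}\,(1+|x-y|)^{d+1}\sum_{Q\ni x,y}\|\Phi_Q\|<\infty .
\]
Then, for every local $A$, the operators $e^{\ii uH_\Lambda}Ae^{-\ii uH_\Lambda}$ converge in norm as $\Lambda\uparrow\Z^d$, locally uniformly in $u$, and the limit defines a strongly continuous group of automorphisms. In our setting the sum over $Q$ is at most $\|\Phi\|\sum_{L>|x-y|_\infty}L^{-d-2}$, so the hypothesis holds. For the model \eqref{eq:model} we always have $\|\Phi\|\leq2M$. The automorphisms preserve $\tau$, so they extend to $\mathcal N$ and to a strongly continuous unitary group on $L^2(\tau)$.

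The norm of $W_Q$ is controlled by the method of Ahlswede and Winter \cite{AW}. Let $N=2^{|Q|}$. A Pauli string $S$ has spectrum in $\{-1,1\}$, so $\|\E e^{y\xi S/N}\|\leq e^{My^2/N^2}$ for real $y$. Applying the Golden--Thompson inequality to the $N^2$ independent terms of $W_Q$, one at a time, gives $\E\Tr e^{yW_Q}\leq Ne^{My^2}$. By Markov's inequality with $y=\pm|Q|/(2M)$,
\begin{equation}\label{eq:norm}
\Prob\big(\|W_Q\|>|Q|\big)\leq2Ne^{-|Q|^2/(4M)}\leq\frac CN ,
\end{equation}
where $C$ depends only on $M$.

\end{document}
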